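# Typical smooth functions are maximized by periodic orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hunt–Ott and Yuan–Hunt conjectures for every expanding map of a closed manifold, in every dimension and every class $C^r$, $0<r\le\infty$: an open, dense and prevalent set of functions is uniquely maximized by a periodic orbit. We prove the same for $2\le r\le\infty$ for every $C^2$ Axiom A surface diffeomorphism, and in higher dimensions under a condition on Lyapunov exponents. For Hölder, Lipschitz and $C^1$ functions we obtain prevalence for all Axiom A diffeomorphisms.

## 1. Introduction

Let $T$ be a continuous map of a compact metric space. For a continuous function $f$ put
$$\beta(f)=\max_\nu\int f\,d\nu ,$$
where $\nu$ ranges over the invariant probability measures. A measure attaining the maximum is *maximizing*.

Shinoda [S] used the convexity of $\beta$ to show that, for systems such as mixing subshifts of finite type, a dense set of continuous functions has uncountably many ergodic maximizing measures. She noted that her perturbation fails in the Lipschitz topology, where maximizing measures lock onto periodic orbits.

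The central conjectures of the field say that periodic optimization is typical for smooth functions. Hunt and Ott [HO] conjectured this in the sense of measure. Yuan and Hunt [YH] conjectured it in the sense of topology, for expanding and Axiom A systems.

### Previous results

- **Topology, low regularity.** Contreras [C] proved the Yuan–Hunt conjecture for Lipschitz functions over expanding maps. Huang, Lian, Ma, Xu and Zhang [HLMXZ] treated hyperbolic systems and Hölder, Lipschitz and $C^1$ functions. Their perturbations are not small in $C^2$.
- **Measure, symbolic systems.** After work of Bochi–Zhang [BZ] and Ding–Li–Zhang [DLZ], Hao, Koval and Li [HKL] proved prevalence for Lipschitz functions on one-sided subshifts of finite type. They announce further work in other settings.
- **Smooth functions.** Gao, Shen and Zhang [GSZ] proved both forms of typicality for real analytic expanding *circle* maps, and deduced versions for a residual set of smooth expanding circle maps. They point out that for $r\ge2$ the Yuan–Hunt conjecture remains open even on the circle, and that parts of their proof are one-dimensional.

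### New results

Call $f$ *$\alpha$-locked* if some periodic orbit carries the unique maximizing measure of $f+g$ for every $g$ of sufficiently small $\alpha$-Hölder norm. In $C^r$, *locked* means $\min(r,1)$-locked. For noninteger $r$, $C^r$ is the usual Hölder space.

A Borel subset of a function space is *prevalent* if some compactly supported probability measure gives full mass to all its translates [HSY]. Prevalent sets are dense. Below, $M$ is a closed smooth manifold.

**Theorem A.** *Let $T$ be any $C^1$ expanding map of $M$. For every $r\in(0,\infty]$, the locked functions are open, dense and prevalent in $C^r(M)$.*

Call an ergodic measure *non-interlaced* if, for $T$ or for $T^{-1}$, there is $\chi>0$ such that all positive Lyapunov exponents are at most $\chi$ and all negative ones are at most $-\chi$.

**Theorem B.** *Let $T$ be a $C^2$ Axiom A diffeomorphism of $M$ whose ergodic measures are non-interlaced. For every $r\in[2,\infty]$, the locked functions are open, dense and prevalent in $C^r(M)$.*

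The exponent condition holds for **every Axiom A surface diffeomorphism**. It also holds for every codimension-one Anosov diffeomorphism preserving a smooth volume, and so for all hyperbolic automorphisms of $\mathbb T^3$.

**Theorem C.** *Let $T$ be any $C^1$ Axiom A diffeomorphism of $M$. The locked functions are prevalent in $C^r(M)$ for $0<r\le1$, and in the space of Lipschitz functions.*

For diffeomorphisms, we do not prove periodicity when $1<r<2$, or when $r>1$ and the exponents are interlaced. For finite $r$, Section 3 still gives almost sure uniqueness and zero entropy in those cases. We do not treat spaces of analytic functions.

### Method

We add a random series to $f$, as in [BZ]. Differentiability of $\beta$ gives uniqueness of the maximizing measure, as in [M2]. A bound on second differences of $\beta$ gives more: the support $K$ has zero entropy, and all fine periodic pseudo-orbits in $K$ have *exactly* the same statistics. The entropy step follows Bressaud–Quas [BQ] and Morris [M1]. Prevalent zero entropy and a related equal-frequency principle appear in the symbolic setting in [HKL].

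If $K$ is infinite, it must therefore have cyclic factors of large order at every scale. For $r\le1$ a short count excludes this.

For larger $r$ we compare the orbits obtained by exchanging pasts and futures. A transversality argument, in the spirit of [T, GSZ], restricts how orbits in $K$ can merge. The main new step, in Section 7, shows that the cyclic factors require more kinds of merging than this restriction allows.

## 2. Setting and the random theorem

Let $X\subset\mathbb R^d$ be compact. Let $T:X\to X$ be a Lipschitz surjection of one of two types.

- **(E)** $T$ is open and, in a metric bi-Lipschitz equivalent to the Euclidean one, expands small distances by a uniform factor greater than $1$.
- **(H)** $X$ is a locally maximal hyperbolic set of a $C^1$ diffeomorphism $T$ of $M\subset\mathbb R^d$.

Let $\Lambda\ge2$ be a Lipschitz constant for $T$, and in case (H) also for $T^{-1}$. An *orbit* is a sequence $x=(x_t)_{t\in\mathbb Z}$ with $Tx_t=x_{t+1}$, and $\sigma$ is the shift on orbits. An *$\varepsilon$-pseudo-orbit* satisfies $|Tx_t-x_{t+1}|\le\varepsilon$.

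We use two standard facts [KH, P, PU]. There are $\omega_0>0$, $C_0\ge1$ and $\theta\in(0,1)$ such that:

**(F1)** If two orbits satisfy $|x_t-y_t|\le\omega_0$ for $t_1\le t\le t_2$, then in that range
$$|x_t-y_t|\le C_0\big(\theta^{t-t_1}|x_{t_1}-y_{t_1}|+\theta^{t_2-t}|x_{t_2}-y_{t_2}|\big).$$
In case (E) the first term can be omitted.

**(F2)** For $\varepsilon\le\omega_1:=\omega_0/(10C_0)$, every $\varepsilon$-pseudo-orbit stays within $C_0\varepsilon$ of an orbit.

By (F1), this shadowing orbit is unique, and it is periodic if the pseudo-orbit is.

We also need the Mañé–Conze–Guivarc'h–Bousch lemma [B, STY]. We include a proof for our setting.

**Lemma 2.1.** *If $f$ is $\alpha$-Hölder, $0<\alpha\le1$, there is an $\alpha$-Hölder $v$ with $F:=\beta(f)-f+v-v\circ T\ge0$.*

*Proof.* Assume $\beta(f)=0$. Let $z$ be a periodic $\varepsilon_0$-pseudo-orbit with jumps $j_t=|Tz_t-z_{t+1}|$, shadowed by $x$. Put $e_t=|x_t-z_t|$. Fix $P$ with $(C_0\theta^P)^\alpha\le1/4$. For small $\varepsilon_0$, applying (F1) to $x$ and the orbit of $z_{t-P}$ gives
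$$e_t\le C_0\theta^P(e_{t-P}+e_{t+P})+C\sum_{|s-t|\le P}j_s .$$
Thus $\sum e_t^\alpha\le C\sum j_t^\alpha$ over a period. Since $\sum f(x_t)\le0$, the *action* $\sum(C_1j_t^\alpha-f(z_t))$ is nonnegative for large $C_1$.

Partition $X$ into finitely many cells of diameter at most $\varepsilon_0/2$. Given a finite $\varepsilon_0/2$-pseudo-orbit, repeatedly pass to the last visit to the current cell and then take one step. This cuts it into boundedly many single steps and segments that close up to periodic $\varepsilon_0$-pseudo-orbits. Its action is therefore uniformly bounded below.

After increasing $C_1$, each jump larger than $\varepsilon_0/2$ pays for this bound and for one step. Then the action is bounded below on all finite sequences. Let $v(x)$ be its infimum over sequences with at least one step that end at $x$. This function is $\alpha$-Hölder, and $v(Tx)\le v(x)-f(x)$. ∎

### The random function

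Fix $r\in(0,\infty)$ and put $\alpha=\min(r,1)$. Choose a smooth compactly supported $\psi\ge0$ on $\mathbb R^d$ with
$$\sum_{i\in\mathbb Z^d}\psi(x-i)=1,\qquad \sum_{i\in\mathbb Z^d}i\,\psi(x-i)=x. \tag{2.1}$$
For example, convolve a product of tent functions with an even mollifier.

For $n\ge1$ let $\psi_{n,i}(x)=\psi(2^nx-i)$. Keep only the $O(2^{nd})$ indices whose supports meet the unit neighbourhood of $X$. Put
$$w_n=n^{-3}2^{-rn},\qquad e_{n,i}=w_n\psi_{n,i},\qquad G=\sum_{n,i}\xi_{n,i}e_{n,i},$$
where the $\xi_{n,i}$ are independent with density $\pi(\xi)=\frac12e^{-|\xi|}$.

Almost surely $|\xi_{n,i}|\le Cn$ for all $n,i$. The supports at each level have bounded overlap, so level $n$ has $C^r$ norm $O(n^{-2})$. Hence $G\in C^r$.

**Theorem 2.2.** *Let $f_0$ be any $\alpha$-Hölder function on $X$. Then $f=f_0+G$ is almost surely $\alpha$-locked in each of these cases:*

1. *$r\le1$, and $T$ is of type (E) or (H);*
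2. *$r>1$, and $T$ is of type (E);*
3. *$r\ge2$, $T$ is of type (H), $T$ and $f_0$ are $C^2$ on $M$, and all ergodic measures on $X$ are non-interlaced.*

In what follows, constants $C$ may depend on the sample $f$.

## 3. Nearly maximizing measures

Sections 3 and 4 apply to every $r$ and to both types of system. For an invariant probability measure $\nu$, write
$$c(\nu)=\beta(f)-\int f\,d\nu=\int F\,d\nu .$$

**Proposition 3.1.** *Almost surely $f$ has a unique maximizing measure $\mu$, and there are $C>0$ and $\gamma\in(0,1)$ such that*
$$\Big|\int\psi_{n,i}\,d(\nu-\mu)\Big|\le Cn^2\big(c(\nu)/w_n\big)^{1/3}, \tag{3.1}$$
$$\Big|\int g\,d(\nu-\mu)\Big|\le C\operatorname{Lip}(g)\,c(\nu)^\gamma \tag{3.2}$$
*for all invariant $\nu$, all $n,i$ and all Lipschitz $g$.*

*Proof.* For $0<h\le1$ put
$$\Delta_{n,i}(h)=\beta(f+he_{n,i})+\beta(f-he_{n,i})-2\beta(f).$$
With the other coefficients fixed, $\beta(f)$ is a convex, nondecreasing, Lipschitz function $b$ of $\xi_{n,i}$. Integrating in that coefficient gives
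$$\mathbb E\Delta_{n,i}(h)=\int_0^h\!\!\int b'(\xi)\big(\pi(\xi-t)-\pi(\xi+t)\big)\,d\xi\,dt\le2h^2\,\mathbb E\,b'(\xi_{n,i}),$$
because $\pi(\xi-t)-\pi(\xi+t)\le2\sinh(t)\,\pi(\xi)$.

Almost surely all these derivatives exist. They then equal $\int e_{n,i}\,d\mu$ for any maximizing $\mu$, so their sum over $i$ is $w_n$. Consequently $\mathbb E\sum_i\Delta_{n,i}(h)\le2h^2w_n$, and
$$\mathbb E\sum_{n,i}\ \sum_{h=1,\frac12,\frac14,\dots}\frac{\Delta_{n,i}(h)}{n^2w_nh^{3/2}}<\infty .$$
Since $\Delta_{n,i}$ is nondecreasing, almost surely $\Delta_{n,i}(h)\le Cn^2w_nh^{3/2}$ for all $n,i$ and $h\le1$.

Let $\mu$ be maximizing. Bound $\beta(f\pm he_{n,i})$ below using $\nu$, and $\beta(f\mp he_{n,i})$ using $\mu$. This gives
$$hw_n\Big|\int\psi_{n,i}\,d(\nu-\mu)\Big|\le c(\nu)+\Delta_{n,i}(h).$$
Take $h=(c(\nu)/w_n)^{2/3}$, or let $h\to0$ if $c(\nu)=0$. This proves (3.1), which is trivial when $c(\nu)>w_n$.

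For (3.2), extend $g$ to $\mathbb R^d$ with the same Lipschitz constant, and normalize it to vanish at a point of $X$. Approximate it by $\sum_i g(2^{-n}i)\psi_{n,i}$. The left side of (3.2) is then at most
$$C\operatorname{Lip}(g)\big(2^{-n}+2^{(d+r+1)n}c(\nu)^{1/3}\big).$$
Optimizing in $n$ proves (3.2), and uniqueness follows. ∎

Fix such an $f$. Let $K=\operatorname{supp}\mu$, and let $Z$ be the union of the orbits on which $F$ vanishes identically. Then $Z$ is compact, $TZ=Z$ and $K\subset Z$. The only invariant probability measure on $Z$ is $\mu$. In particular $K$ is minimal.

Let $z_1,\dots,z_L$ be a periodic $\varepsilon$-pseudo-orbit in $Z$, with $\varepsilon\le\omega_1$. The measure $\nu$ on its shadowing orbit has $c(\nu)\le C\varepsilon^\alpha$. By (3.2),
$$\Big|\frac1L\sum_{t=1}^Lg(z_t)-\int g\,d\mu\Big|\le C\operatorname{Lip}(g)\,\varepsilon^{\alpha\gamma}. \tag{3.3}$$

**Proposition 3.2.** *The map $T|_Z$ has zero topological entropy, and $Z$ can be covered by $N(\varepsilon)=\varepsilon^{-o(1)}$ sets of diameter at most $\varepsilon$. In particular, $Z$ is totally disconnected.*

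*Proof.* Take a finite open cover $\mathcal U$ of $Z$ by sets of diameter at most $\omega_0$. Let $\mathcal U_n$ be a smallest subcover of $\bigvee_{t=0}^{n-1}T^{-t}\mathcal U$. Put $V_n=\#\mathcal U_n$ and $h=\lim\frac1n\log V_n=\inf\frac1n\log V_n$.

Draw an edge $U\to U'$ in $\mathcal U_n$ when $U\cap T^{-n}U'\ne\emptyset$. There are at least $V_{nL}\ge e^{hnL}$ paths with $L$ vertices.

Suppose there is no cycle of length less than $2L$. Then each such path has distinct vertices. It is also determined by its vertex set, since two vertices occurring in opposite orders would give a short cycle. Hence
$$e^{hnL}\le\binom{V_n}{L}\le(eV_n/L)^L,$$
so $L\le eV_ne^{-hn}=e^{o(n)}$. Thus the graph has a cycle $(U_i)$ of length $e^{o(n)}$.

Choose $z_i\in U_i\cap T^{-n}U_{i+1}$. Concatenate the segments $T^tz_i$ with $\lfloor n/2\rfloor\le t<\lfloor n/2\rfloor+n$. By (F1) this is a periodic $C\theta^{n/2}$-pseudo-orbit $W_n$ with $e^{o(n)}$ points.

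Apply (3.3) to $\operatorname{dist}(\cdot,W_n)$. The $\theta^{\alpha\gamma n/4}$-neighbourhood of $W_n$ has $\mu$-measure tending to $1$. Since $T$ is Lipschitz, this neighbourhood is covered by $e^{o(n)}$ Bowen balls of length $\lfloor cn\rfloor$ and radius $o(1)$, for a fixed $c>0$. Katok's entropy formula [K] gives $h_\mu(T)=0$. The variational principle gives $h_{\rm top}(T|_Z)=0$.

Finally, the $e^{o(n)}$ sets $T^nU$, $U\in\mathcal U_{2n+1}$, cover $Z$ and have diameter at most $C\theta^n$. ∎

We will twice use the following **shortening procedure**. Partition $Z$, or $K$, into at most $N(\varepsilon)$ cells of diameter at most $\varepsilon$, and mark a point in each. Replace each point of a periodic $\varepsilon$-pseudo-orbit by the marked point of its cell. Cutting at repeated points splits the result into periodic $(\Lambda+2)\varepsilon$-pseudo-orbits of length at most $N(\varepsilon)$.

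**Proposition 3.3.** *If $K$ is finite, then $f$ is $\alpha$-locked.*

*Proof.* Here $K$ is a periodic orbit. We first show $Z=K$.

Let $z\in Z$. An orbit in $Z$ through $z$ accumulates on $K$ in both time directions, because both limit sets carry $\mu$. So $z$ lies on a periodic $\varepsilon$-pseudo-orbit in $Z$ for every $\varepsilon>0$. Shorten it, with $z$ as a marked point, and apply (3.3) to $\operatorname{dist}(\cdot,K)$. We get $\operatorname{dist}(z,K)\le CN(\varepsilon)\varepsilon^{\alpha\gamma}\to0$.

Let $V=\{\operatorname{dist}(\cdot,K)\ge\omega\}$, with $\omega$ so small that every orbit segment avoiding $V$ is $\omega_0$-close to an orbit segment in $K$. Since $Z=K$, compactness gives $P$ and $c>0$ such that $\sum_{|t|\le P}F(x_t)\ge c$ for every orbit with $x_0\in V$. Also, (F1) gives
$$\operatorname{dist}(x_0,K)^\alpha\le C\sum_{t\in\mathbb Z}\theta^{\alpha|t|}\mathbf 1_V(x_t).$$
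Lifting an invariant $\nu$ to the space of orbits, we obtain
$$\int\operatorname{dist}(\cdot,K)^\alpha\,d\nu\le C\nu(V)\le C'c(\nu).$$

If $L$ is the period of $K$, then $\frac1L\sum_{t<L}g\circ T^t$ equals $\int g\,d\mu$ on $K$. Its Hölder seminorm is at most $C[g]_\alpha$. Therefore $|\int g\,d(\nu-\mu)|\le C[g]_\alpha\,c(\nu)$, which proves locking. ∎

**From now on we assume that $K$ is infinite, and derive a contradiction.**

## 4. Cyclic factors

Let $q(\varepsilon)$ be the greatest common divisor of the lengths of periodic $\varepsilon$-pseudo-orbits in $K$. If $\varepsilon'\le\varepsilon$, then $q(\varepsilon)$ divides $q(\varepsilon')$.

By minimality, any two points of $K$ are joined by an $\varepsilon$-pseudo-orbit in $K$. The length of such a pseudo-orbit from a fixed base point to $z$ defines a *phase* $\varphi_\varepsilon(z)\in\mathbb Z/q(\varepsilon)$. Since $TK=K$,
$$\varphi_\varepsilon(Tz)=\varphi_\varepsilon(z)+1,\qquad \varphi_\varepsilon(z)=\varphi_\varepsilon(z')\ \text{ if }|z-z'|\le\varepsilon .$$
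Every fibre of $\varphi_\varepsilon$ has measure $1/q(\varepsilon)$.

**Proposition 4.1.** *Fix $\lambda>\max(r,1)$. For all small $\varepsilon$, every nonempty $Y\subset K$ with $\operatorname{dist}(Y,K\setminus Y)>\varepsilon$ satisfies*
$$q(\varepsilon^\lambda)\,\mu(Y)\in\{1,2,3,\dots\}.$$

*Proof.* Put $\eta=\varepsilon^\lambda$. Choose $n$ so that the supports of the $\psi_{n,i}$ have diameter in $(\varepsilon/2,\varepsilon]$. Let $g$ be the sum of those $\psi_{n,i}$ whose supports meet $Y$. Then $g=\mathbf 1_Y$ on $K$ and $\operatorname{Lip}(g)\le C/\varepsilon$. The sum has $\varepsilon^{-o(1)}$ terms, by Proposition 3.2.

Consider a periodic $(\Lambda+2)\eta$-pseudo-orbit in $K$. By shadowing and (3.1), its frequency of visits to $Y$ differs from $\mu(Y)$ by at most
$$C\eta/\varepsilon+\varepsilon^{-o(1)}(\eta^\alpha/\varepsilon^r)^{1/3}\le\varepsilon^\kappa .$$
Here $\kappa>0$ is independent of $Y$ and $\varepsilon$, because $\lambda>1$ and $\lambda\alpha>r$.

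For pseudo-orbits of length at most $N(\eta)$, these frequencies are fractions with denominator at most $N(\eta)$. Since $2\varepsilon^\kappa<N(\eta)^{-2}$, they are all equal. Shortening preserves membership in $Y$, so *every* periodic $\eta$-pseudo-orbit in $K$ has this same frequency.

Closing longer and longer recurrent orbit segments shows, by unique ergodicity, that the common frequency is $\mu(Y)$. Thus $L\mu(Y)$ is an integer for every length $L$ in the definition of $q(\eta)$. So $q(\eta)\mu(Y)$ is an integer. It is positive because $Y$ is open in $K$. ∎

## 5. Proof of Theorem 2.2 for $r\le1$

An *$\varepsilon$-component* of $K$ is a class of the equivalence relation generated by $|z-z'|\le\varepsilon$. For small $\varepsilon$ its diameter is at most $2\varepsilon N(\varepsilon)\le\varepsilon^{1/2}$. It lies in one fibre of $\varphi_\varepsilon$.

Fix any $\lambda>1$. By Proposition 4.1, each component has measure at least $1/q(\varepsilon^\lambda)$. So each fibre contains at most $q(\varepsilon^\lambda)/q(\varepsilon)$ components. Also $q(\varepsilon)\to\infty$ as $\varepsilon\to0$, since $K$ is infinite.

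Put $\tau=\lfloor\log(1/\varepsilon)/(3\log\Lambda)\rfloor$. Suppose two orbits lie in the same $\varepsilon$-component at each time $j\tau$ with $|j|\le A$. They are then $\omega_0$-close throughout $[-A\tau,A\tau]$. If the integer $A=A(\theta,\Lambda)$ is large enough, (F1) makes them $\varepsilon^4$-close at time $0$.

The phase at time $0$ determines the phases at all other times. Counting the possible sequences of components therefore gives
$$q(\varepsilon^4)\le q(\varepsilon)\big(q(\varepsilon^\lambda)/q(\varepsilon)\big)^{2A+1}.$$

Let $Q(t)=\log q(e^{-2^t})$, $J=2(2A+1)$ and $\lambda=2^{1/J}$. For all large $t$,
$$Q(t+2)-Q(t)\le\tfrac J2\big(Q(t+1/J)-Q(t)\big).$$
Sum this inequality at the points $t+j/J$, $0\le j<J$. Since $Q$ is nondecreasing,
$$Q(t+2)-Q(t+1)\le\tfrac12\big(Q(t+1)-Q(t)\big).$$
So $Q$ is bounded, a contradiction. This proves case 1. ∎

## 6. Exchanging pasts and futures

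We now treat cases 2 and 3, so $f$ is Lipschitz. In case 3 we impose all almost sure statements for both $T$ and $T^{-1}$, which have the same maximizing measure. We may thus assume that the positive exponents of $\mu$ are at most $\chi$ and the negative ones at most $-\chi$.

### 6.1. Rectangles

If two orbits satisfy $|x_0-y_0|\le\omega_1$, let $x*y$ be the orbit shadowing the sequence equal to $x_t$ for $t<0$ and to $y_t$ for $t\ge0$. It is $\omega_0/5$-close to $x$ for $t\le0$, and to $y$ for $t\ge0$.

For four orbits that are pairwise $\omega_1$-close at time $0$, define a linear functional $R=R(x,x';y,y')$ by
$$R(g)=\sum_{t\in\mathbb Z}\Big[g((x*y)_t)-g((x*y')_t)-g((x'*y)_t)+g((x'*y')_t)\Big].$$
By (F1), the $t$-th term is $O(\operatorname{Lip}(g)\theta^{|t|})$. The functional is antisymmetric and additive in each pair of arguments. For example,
$$R(x,x'';y,y')=R(x,x';y,y')+R(x',x'';y,y').$$

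It vanishes on constants and on Lipschitz coboundaries. Lemma 2.1 therefore gives the exchange inequality familiar from Aubry–Mather theory: for orbits $x,y$ in $K$,
$$R(x,y;x,y)(f)=\sum_t\big[F((x*y)_t)+F((y*x)_t)\big]\ge0. \tag{6.1}$$

Put $\|R\|=\max_{n,i}|R(e_{n,i})|$. The maximum exists because $\operatorname{Lip}(e_{n,i})\to0$.

**Lemma 6.1.** *Almost surely the following holds for every $\delta\in(0,1)$ and all sufficiently small $\varepsilon$. If $R$ is formed from orbits in $K$ that are pairwise $\omega_1/3$-close at time $0$, and $\|R\|\ge\varepsilon$, then $|R(f)|\ge\varepsilon^{1+\delta}$.*

*Proof.* For a deterministic $R$ and $\zeta>0$, conditioning on all coefficients but one gives
$$\mathbb P\big(|R(f)|<\zeta\|R\|\big)\le\zeta .$$
Since $K$ is random, we approximate its orbits by deterministic families.

Fix a countable dense set $X_0\subset X$. Take an integer $P\ge1$ and a finite set $E\subset X_0$. Say that an orbit $x$ has *itinerary* $(z_j)_{-n\le j<n}\in E^{2n}$ if
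$$|x_{jP+t}-T^tz_j|\le\omega_1/6\qquad(-n\le j<n,\ 0\le t<P).$$
For each itinerary that occurs, fix one representative orbit. The representatives form at most $(\#E)^{8n}$ functionals $R'$. By Borel–Cantelli, almost surely, for every $(P,E)$ and all large $n$, all of them satisfy
$$|R'(f)|\ge n^{-2}(\#E)^{-8n}\|R'\|.$$

Let $\eta>0$. Since $K$ has zero entropy, we can choose $(P,E)$ with $\#E\le e^{\eta P}$ so that every orbit in $K$ has an itinerary for every $n$.

Replace the four orbits defining $R$ by representatives, obtaining $R'$. Corresponding spliced orbits are $\omega_0$-close on $[-nP,nP)$. Using (F1) for $|t|\le nP/2$ and the bound on the tails elsewhere,
$$|(R-R')(g)|\le C\operatorname{Lip}(g)\,\theta^{nP/2}.$$
Hence
$$|R(f)|\ge n^{-2}e^{-8\eta nP}\varepsilon-C\theta^{nP/2}.$$
Take the least $n$ with $\theta^{nP/2}\le\varepsilon^3$. If $\eta$ was chosen small in terms of $\delta$, the right side exceeds $\varepsilon^{1+\delta}$ for small $\varepsilon$. ∎

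### 6.2. Coding

Partition $K$ into finitely many clopen sets of diameter at most $\omega_1/3$. Let $\omega_2\in(0,1)$ be a lower bound for their mutual distances. For an orbit $x$ in $K$, let $x[t]$ be the label of the set containing $x_t$. Orbits *agree* on a set of times if their labels coincide there.

By (F1), the labels identify the orbits in $K$ with an infinite minimal two-sided subshift. The measure of a word means the $\mu$-measure of its cylinder.

For orbits with $x[0]=y[0]$, put
$$n(x,y)=\min\{t\ge0:x[t]\ne y[t]\}\in[1,\infty],$$
$$\rho(x,y)=|x_0-(x*y)_0|+|y_0-(y*x)_0|.$$
Thus $\rho$ measures distance in the unstable direction.

Let $a=\frac12\log(1/\theta)$. There is $b>a$ such that, whenever $n=n(x,y)$ is large enough,
$$e^{-bn}\le\rho(x,y)\le e^{-an}. \tag{6.2}$$
The upper bound follows from (F1). For the lower bound, $(x*y)_n$ is $C\theta^n$-close to $y_n$. So it is at distance at least $\omega_2/2$ from $x_n$, and $\rho\ge\Lambda^{-n}\omega_2/2$.

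If $x,y$ agree on $[-t,0]$, splicing at time $-t$ or at time $0$ gives the same orbit, by (F1). Consequently
$$\rho(\sigma^{-t}x,\sigma^{-t}y)\le C_0\theta^t\rho(x,y). \tag{6.3}$$

### 6.3. The size of a rectangle

**Lemma 6.2.** *Fix $\delta\in(0,1)$ and $A>0$, and let $k$ be large. Let $x,x',y,y'$ be orbits in $K$ that all agree on $[0,k)$. Write $R=R(x,x';y,y')$ and $\rho=\rho(y,y')$.*

*(a) We have $|R(f)|\le\rho^{1-\delta}$. If $x,x'$ also agree on $[-k,0)$, then $|R(f)|\le\theta^{k/2}\rho^{1-\delta}$.*

*(b) If $x[-1]\ne x'[-1]$ and $\rho\ge e^{-Ak}$, then $\|R\|\ge e^{-\delta k}\rho$.*

*Proof.* Put $z^1=x*y$, $z^2=x*y'$, $z^3=x'*y$, $z^4=x'*y'$, and
$$u_t=|z^1_t-z^2_t|+|z^3_t-z^4_t|,\qquad s_t=|z^1_t-z^3_t|+|z^2_t-z^4_t|.$$
By (F1),
$$u_t\le C_0\theta^{t'-t}u_{t'}\quad(t\le t'<k),\qquad s_{t'}\le C_0\theta^{t'-t}s_t\quad(0\le t\le t'). \tag{6.4}$$
If $x,x'$ agree on $[-k,0)$, the second inequality holds for $-k\le t\le t'$. Both $u_0$ and $\rho$ are $O(\theta^k)$.

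**Proof of (a) in case (E).** Here $(x*y)_t=y_t$ for $t\ge0$. So $u_0=\rho$, and $s_t=0$ for $t\ge0$. Under the extra hypothesis, $s_t=0$ for $t\ge-k$. The $t$-th term of $R(f)$ is at most $\operatorname{Lip}(f)\min(u_t,s_t)$ in absolute value. Summing gives the bounds $C\rho$ and $C\theta^k\rho$, which suffice.

**Proof of (a) in case (H).** Put
$$\square_t=z^1_t-z^2_t-z^3_t+z^4_t\in\mathbb R^d,\qquad S=\sum_tu_ts_t.$$

*Step 1: reduction to $S$.* For a compactly supported $C^2$ map $g$ on $\mathbb R^d$, integration along the segments $[z^2_t,z^1_t]$ and $[z^4_t,z^3_t]$ gives
$$g(z^1_t)-g(z^2_t)-g(z^3_t)+g(z^4_t)=Dg(z^1_t)\square_t+O(u_ts_t). \tag{6.5}$$
Let $\Pi$ be the nearest-point projection onto $M$. Apply (6.5) to cut-off versions of $\Pi$ and $T\circ\Pi$. The tangent vectors $v_t=D\Pi(z^1_t)\square_t$ then satisfy
$$\square_t=v_t+O(u_ts_t),\qquad v_{t+1}=DT(z^1_t)v_t+O(u_ts_t+u_{t+1}s_{t+1}).$$
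The sequence $(v_t)$ is bounded. Solving for its stable component from the past and its unstable component from the future gives $\sum|v_t|\le CS$. Applying (6.5) also to $f$, we get
$$\sum_t|\square_t|\le CS,\qquad |R(f)|\le CS. \tag{6.6}$$

*Step 2: the exponent condition.* Let $0<\eta<\chi$. By the uniform subadditive ergodic theorem for uniquely ergodic systems [F], there is $P$ such that, everywhere on $K$,
$$\|DT^P\|<e^{(\chi+\eta)P},\qquad \|DT^P|_{E^s}\|<e^{(\eta-\chi)P}.$$
By continuity, there is $\omega>0$ with the following property. For two points within $\omega$ of each other and of $K$, the map $T^P$ multiplies their distance by at most $e^{(\chi+\eta)P}$. If they lie on one local stable manifold, the factor is at most $e^{(\eta-\chi)P}$.

After a bounded time, $z^1,z^3$ stay $\omega/2$-close to $y$, and $z^2,z^4$ stay $\omega/2$-close to $y'$. Hence
$$s_t\le Ce^{(\eta-\chi)t}s_0,\qquad u_t\le Ce^{(\chi+\eta)t}u_0\qquad(t\ge0).$$
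(Once one of the distances in $u_t$ has exceeded $\omega$, its bound holds at all later times because $X$ is bounded.)

Given $\zeta\in(0,1)$, choose $\eta$ with $(1-\zeta)(\chi+\eta)+\eta-\chi<0$. Then
$$\sum_{t\ge0}u_ts_t\le C\sum_{t\ge0}u_t^{1-\zeta}s_t\le C_\zeta u_0^{1-\zeta}s_0 .$$
Using (6.4) for $t<0$, we obtain
$$S\le C_\zeta u_0^{1-\zeta},\qquad\text{and}\qquad S\le C_\zeta k\theta^ku_0^{1-\zeta}\ \text{ if $x,x'$ agree on }[-k,0). \tag{6.7}$$

*Step 3: comparison of $u_0$ and $\rho$.* Suppose $u_0>0$. Fix a small $\kappa>0$ and put $t=\lceil\kappa\log(1/u_0)\rceil$. Since $\Lambda^tu_0\le\omega_0$ for large $k$, (F1) gives $u_t\ge\theta^{-t}u_0/C_0$.

Take $\zeta<\kappa\log(1/\theta)$ in (6.7). By (6.6), $|\square_t|\le u_t/3$ for large $k$. Both distances in $u_t$ are therefore at least $u_t/3\ge u_0$. So both distances in $u_0$ are at least $\Lambda^{-t}u_0$. As $\kappa$ is arbitrary, both equal $u_0^{1+o(1)}$, uniformly as $k\to\infty$.

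Apply this conclusion in turn to the quadruples $(y,y';y,y')$, $(x,y;y,y')$ and $(x,x';y,y')$. The first has $u_0=\rho$, and consecutive quadruples share one of the two distances. Thus our original quadruple satisfies
$$u_0=\rho^{1+o(1)}, \tag{6.8}$$
with $u_0=0$ if $\rho=0$. Now (a) follows from (6.6)–(6.8).

**Proof of (b).** Fix a small $\kappa>0$ and put $m=\lfloor\kappa k\rfloor$. Let $w$ be the word $x[-1]\cdots x[m]$.

- In case (E), let $Y\subset K$ be the set of points whose labels at times $0,\dots,m+1$ spell $w$. Put $t_*=-1$.
- In case (H), use the times $-m-1,\dots,0$ instead. Put $t_*=m$.

In both cases $x_{t_*}\in Y$ and $x'_{t_*}\notin Y$. Also $\operatorname{dist}(Y,K\setminus Y)\ge\Delta:=\omega_2\Lambda^{-m-1}$.

For any fixed $\tau$ and large $k$,
$$x_t,\ x'_t\notin Y\qquad(t_*-\tau\le t<t_*). \tag{6.9}$$
Otherwise $x[0]\cdots x[m]$ would have a period at most $\tau$. Such words have bounded length, because $K$ has no periodic point.

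Let $\ell$ be a linear function of norm one with $\ell(z^1_{t_*}-z^2_{t_*})=|z^1_{t_*}-z^2_{t_*}|$. Take the least $n$ for which the supports of the $\psi_{n,i}$ have diameter at most $\Delta/4$. Put $g=\sum\ell(2^{-n}i)\psi_{n,i}$, summing over supports that meet the $\Delta/4$-neighbourhood of $Y$.

By (2.1), $g=\ell$ on that neighbourhood, and $g=0$ on the $\Delta/4$-neighbourhood of $K\setminus Y$. Moreover
$$|R(g)|\le C2^{nd}w_n^{-1}\|R\|\le e^{C(m+1)}\|R\|,$$
with $C$ independent of $\kappa$. Since $\kappa$ can be arbitrarily small, it suffices to show $|R(g)|\ge c\rho$ for a constant $c>0$.

By (F1), each $z^j_t$ is $C\theta^{k/2}$-close to the orbit supplying its past when $t\le k/2$, and to the orbit supplying its future when $t>k/2$. For small $\kappa$, this error is less than $\Delta/4$. So for $t\le t_*$ the $t$-th term of $R(g)$ is
$$\mathbf 1_Y(x_t)\,\ell(z^1_t-z^2_t)-\mathbf 1_Y(x'_t)\,\ell(z^3_t-z^4_t).$$
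By (6.4) and (6.9), these terms sum to
$$|z^1_{t_*}-z^2_{t_*}|+O(\theta^\tau u_{t_*}). \tag{6.10}$$

In case (E), all later terms vanish. The main term in (6.10) is at least $\rho/(2\Lambda)$, and $u_{-1}\le C\rho$. A large $\tau$ finishes the proof.

In case (H), let $n'=n(y,y')$, which is finite by (6.2). For $m<t<n'$, the relevant windows of labels coincide for all four points. The $t$-th term is then $0$ or $\ell(\square_t)$. For $t\ge n'$ it is at most $s_t$ in absolute value. Since $u_{n'}\ge\omega_2/2$,
$$\sum_{t\ge n'}s_t\le Cs_{n'}\le C'u_{n'}s_{n'}\le C'S.$$
The main term in (6.10) is at least $(u_m-|\square_m|)/2$. Hence
$$|R(g)|\ge\big(\tfrac12-C\theta^\tau\big)u_m-CS .$$
Now $u_m\ge\theta^{-m}u_0/C_0$. Since $\rho\ge e^{-Ak}$, (6.7) and (6.8) give $u_0=e^{o(k)}\rho$ and $S\le e^{o(k)}\rho$. Thus $|R(g)|\ge\rho$ for large $\tau$ and $k$. ∎

### 6.4. Forks

A *$k$-fork* is a pair $(x,x')$ of orbits in $K$ that agree on $[0,k)$ and satisfy $x[-1]\ne x'[-1]$. Its *type* is the ordered pair of words read by $x$ and $x'$ on $[-k,k)$.

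**Proposition 6.3.** *Fix $A>0$ and let $k$ be large. Let $(x,x')$ and $(y,y')$ be $k$-forks of the same type, and let*
$$\varepsilon\ge\max\{\rho(x,x'),\ \rho(y,y'),\ e^{-Ak}\}.$$
*If $x,y$ agree on $[-t,0]$ with $t\ge k$, then*
$$\rho(\sigma^{-t}x,\sigma^{-t}y)\le e^{-at}\varepsilon .$$
*The same holds with $x',y'$ in place of $x,y$.*

*Proof.* Put $\rho=\rho(x,y)$. By (6.3) and symmetry, it suffices to prove $\rho\le\theta^{-k/4}\varepsilon$. We may assume $\rho>\varepsilon$.

Let $R_0=R(x,x';x,y)$. Additivity gives
$$R(x,y';x,y')=R_0+R(x',y';x,y)+R(x,y';y,y'),$$
$$R(y,x';y,x')=-R_0+R(x,y;x,y)+R(y,x';x,x').$$
Both left sides are nonnegative on $f$, by (6.1). So Lemma 6.2(a) gives
$$|R_0(f)|\le\theta^{k/2}\rho^{1-\delta}+\varepsilon^{1-\delta}.$$
Lemmas 6.1 and 6.2(b) give $|R_0(f)|\ge(e^{-\delta k}\rho)^{1+\delta}$. Since $\rho,\varepsilon\ge e^{-Ak}$, it follows that
$$\rho\le e^{2\delta(1+A)k}\big(\theta^{k/2}\rho+\varepsilon\big).$$
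For small $\delta$ and large $k$, this yields $\rho\le\theta^{-k/4}\varepsilon$. ∎

## 7. Counting forks

We show that Propositions 4.1 and 6.3 cannot both hold for an infinite $K$.

Fix a large integer $B\ge\max(3,1+b/a)$ and put $m_j=B^j$. Let $q_j=q(\theta^{m_j/3})$. For an orbit $x$ in $K$, let $\varphi_j(x)\in\mathbb Z/q_j$ be the corresponding phase of $x_0$. If $B$ is large enough, the following hold for all large $j$.

- **(P1)** Orbits that agree at $m_j-1$ consecutive times have the same $\varphi_j$.
- **(P2)** Every word of length $m_j$ occurring in $K$ has measure at least $1/q_{j+1}$.
- **(P3)** $q_{j+1}>\max(q_j,m_j)$.

For (P1), the orbits are $C\theta^{m_j/2}$-close at the middle time, and phase differences do not depend on time. For (P2), apply Proposition 4.1: distinct cylinders of length $m_j$ are more than $\omega_2\Lambda^{-m_j}$ apart.

For (P3), let $p(m)$ be the number of words of length $m$. The subshift is infinite, so $p$ is strictly increasing and $p(m)>m$, by the Morse–Hedlund theorem. Then (P1) and (P2) give $q_j\le p(m_j-1)<p(m_j)\le q_{j+1}$.

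Put $J=2B^{10}$ and $A=bB^{3J+6}$. Let $i$ be large and set $k=m_i$. We count the types of $k$-forks in two ways.

### 7.1. Upper bound

**Lemma 7.1.** *There are at most $q_{i+2}^2/(m_iq_i)$ types of $k$-forks.*

*Proof.* By (P1), each word of length $3k$ has a well-defined phase $\varphi_i$ at its first letter. By (P2), it has measure at least $1/q_{i+2}$. So each phase has at most $q_{i+2}/q_i$ such words. Hence there are at most $q_{i+2}^2/q_i$ ordered pairs of such words with equal phases.

Choose one fork of each type. For $0\le t<k$, read its two orbits on $[-k-t,2k-t)$. This gives a pair of words with equal phases.

Number their letters from $0$. The index $k+t-1$ is a disagreement followed by $k$ agreements, and only one index in $[k-1,2k-2]$ can have this property. So the pair of words determines both $t$ and the type. ∎

### 7.2. Lower bound

Let $i<j\le i+3J+4$. A *$j$-slip* is a $k$-fork $(x,x')$ with
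$$\rho(x,x')\le e^{-am_j},\qquad \varphi_{j+2}(x)\ne\varphi_{j+2}(x').$$
By (6.2) and (P1), every $j$-slip satisfies
$$m_{j-1}<n(x,x')<m_{j+2},\qquad \rho(x,x')\ge e^{-bm_{j+2}}\ge e^{-Ak}. \tag{7.1}$$
In particular $\varphi_{j-1}(x)=\varphi_{j-1}(x')$. Call this common value the *position* of the slip.

Call a $j$-slip $(x,x')$ *terminal* if there is no $k$-fork $(y,y')$ of the same type with
$$\rho(y,y')\le\rho(x,x')\quad\text{and}\quad\varphi_{j+2}(y)=\varphi_{j+2}(y'). \tag{7.2}$$

**Lemma 7.2.** *The terminal $j$-slips have at least $q_{j-1}/m_{j+3}$ different types.*

*Proof.* Fix $c\in\mathbb Z/q_{j-1}$ and an orbit $x$ with $\varphi_{j-1}(x)=c$. The word read by $x$ on $[0,m_j)$ has measure at least $1/q_{j+1}>1/q_{j+2}$. Its cylinder is therefore not contained in one fibre of $\varphi_{j+2}$.

So some $x'$ agrees with $x$ on $[0,m_j)$ and has a different $\varphi_{j+2}$. Move left to their first disagreement. By (P1), this produces a $j$-slip at a position $c-t_0$ with $0\le t_0<m_{j+2}$.

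Now let $(x,x')$ be any nonterminal $j$-slip, and take $(y,y')$ as in (7.2). Then $\varphi_{j+2}(x)\ne\varphi_{j+2}(y)$ or $\varphi_{j+2}(x')\ne\varphi_{j+2}(y')$. By symmetry, assume the former.

Let $t\ge k$ be maximal such that $x,y$ agree on $[-t,0]$. It is finite by (P1). Proposition 6.3 and (7.1) give
$$\rho(\sigma^{-t}x,\sigma^{-t}y)\le e^{-at}\rho(x,x').$$
Thus $(\sigma^{-t}x,\sigma^{-t}y)$ is another $j$-slip, and its position has decreased by $t$.

Repeat this step. By the lower bound for $\rho$ in (7.1), the process reaches a terminal slip after a total displacement of at most $(b/a)m_{j+2}$.

So for every $c$ there is a terminal $j$-slip at a position $c-t$ with $0\le t<(1+b/a)m_{j+2}\le m_{j+3}$. The terminal $j$-slips therefore occupy at least $q_{j-1}/m_{j+3}$ positions.

It remains to see that two $j$-slips $(x,x')$ and $(y,y')$ of the same type have the same position. Proposition 6.3 with $t=k$ gives $\rho(\sigma^{-k}x,\sigma^{-k}y)\le e^{-am_j}$. By (6.2), $x$ and $y$ agree at more than $m_{j-1}$ consecutive times. Now use (P1). ∎

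**Lemma 7.3.** *If $j'\ge j+3$, a terminal $j$-slip and a $j'$-slip have different types.*

*Proof.* Let $(x,x')$ be a $j$-slip and $(y,y')$ a $j'$-slip. By (7.1),
$$\rho(y,y')\le e^{-am_{j+3}}\le e^{-bm_{j+2}}\le\rho(x,x').$$
Also $n(y,y')>m_{j+2}$, so $\varphi_{j+2}(y)=\varphi_{j+2}(y')$. If the types were equal, $(x,x')$ would not be terminal. ∎

### 7.3. The contradiction

Apply the three lemmas with $j=i+3l+1$ for $2\le l\le J+1$. For all large $i$,
$$\sum_{l=2}^{J+1}\frac{q_{i+3l}}{m_{i+3l+4}}\le\frac{q_{i+2}^2}{m_iq_i}\le\frac{q_{i+3}^2}{m_iq_i}.$$
Set $i=3n$ and $L_n=\log(q_{3n}/m_{3n-1})$. For all $n$ from some $n_1$ on, this reads
$$\sum_{l=2}^{J+1}e^{L_{n+l}}\le B^{10}e^{2L_{n+1}-L_n}.$$
By (P3), we also have $L_n\ge0$ and $L_{n+1}\ge L_n-3\log B$.

The inequality of arithmetic and geometric means gives
$$\log J+\frac1J\sum_{l=2}^{J+1}(L_{n+l}-L_{n+1})\le10\log B+L_{n+1}-L_n. \tag{7.3}$$
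Sum (7.3) over $n_1\le n\le N$. For each $l\ge2$,
$$\sum_{n=n_1}^N(L_{n+l}-L_{n+1})=L_{N+2}+\dots+L_{N+l}-O(1)\ge L_{N+1}-O(1),$$
with errors independent of $N$. The differences on the right of (7.3) sum to $L_{N+1}-L_{n_1}$.

Hence $(N-n_1+1)(\log J-10\log B)$ is bounded above as $N\to\infty$. But $\log J-10\log B=\log2$.

This contradiction shows that $K$ is finite. Proposition 3.3 completes the proof of Theorem 2.2. ∎

## 8. Proof of Theorems A, B and C

Embed $M$ smoothly in $\mathbb R^d$. An expanding map is of type (E) with $X=M$. For an Axiom A diffeomorphism, take $X$ to be the nonwandering set. It is of type (H) and carries every invariant measure. The set of locked functions is open by definition.

**Finite $r$.** For large $C$, the event $\{|\xi_{n,i}|\le Cn\text{ for all }n,i\}$ has positive probability. Conditioned on it, the series for $G$ converges in $C^r$ uniformly in the coefficients, so its law has compact support. Theorem 2.2 holds for every $f_0$, and therefore gives prevalence. The choice $r=1$ also covers the Lipschitz space.

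**The case $r=\infty$.** Let $\mathcal L\subset C^2(M)$ be the open set of locked functions. Let $\mathcal B_n$ be the closure in $C^2$ of the $C^3$ ball of radius $n$. This set is compact.

We construct independent random functions $g_n$ and numbers $\eta_n>0$ inductively. Start with a small multiple $g_n$ of the conditioned series for $r=n+3$, chosen so that all its partial sums have $C^{n+3}$ norm at most
$$2^{-n}\min(1,\eta_1,\dots,\eta_{n-1}).$$
Locking is invariant under positive scaling. So $f+g_n\in\mathcal L$ almost surely, for each $f\in\mathcal B_n$. By compactness there is $\eta_n>0$ such that
$$\mathbb P\big(\operatorname{dist}_{C^2}(f+g_n,\mathcal L^c)>2\eta_n\big)\ge1-2^{-n}\qquad(f\in\mathcal B_n).$$
Truncate the series far enough out that this still holds with $\eta_n$ in place of $2\eta_n$. Now $g_n$ takes values in a compact subset of a finite-dimensional subspace of $C^\infty(M)$.

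The sum $g=\sum g_n$ has a compactly supported law in $C^\infty(M)$. Fix $f\in C^\infty(M)$. For large $n$ we always have
$$f+g_1+\dots+g_{n-1}\in\mathcal B_n,\qquad \sum_{l>n}\|g_l\|_{C^2}<\eta_n.$$
Thus $\mathbb P(f+g\in\mathcal L)\ge1-2^{-n}$ for all large $n$, so this probability is $1$. ∎
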